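\documentclass[a4paper,11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{indentfirst}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\tO}{\widetilde O}

\title{Irregularity Strength of Graphs with Given Minimum Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $s(G)$ be the least $K$ for which the edges of $G$ can be given weights from $\{1,\ldots,K\}$ so that all weighted degrees are distinct. We prove that $s(G)\le n/\delta+C$ for every $n$-vertex graph with minimum degree $\delta\ge1$ and no isolated edge, where $C$ is an absolute constant. This is the generalized Faudree--Lehel conjecture, previously known for $\delta\ge n^{0.8+\varepsilon}$. We start from a random weighting whose weighted degrees have density at most one, and remove its errors by switchings in a sparse reservoir.
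\end{abstract}

\section{Introduction}

How small can the edge weights of a graph be kept if no two vertices may have the same weighted degree? Counting gives one obstruction. With weights in $\{1,\ldots,K\}$, a vertex of degree $\delta$ has only $\delta(K-1)+1$ possible weighted degrees, so a $\delta$-regular graph on $n$ vertices needs $K\ge n/\delta$. We show that, up to an additive constant, no graph of minimum degree $\delta$ needs more.

Graphs are finite and simple, and $d_v$ is the degree of $v$. For an edge weighting $w$, the \emph{sum} at $v$ is $w(v)=\sum_{e\ni v}w(e)$. The \emph{irregularity strength} $s(G)$ is the least $K$ such that some $w:E(G)\to\{1,\ldots,K\}$ has distinct sums. Throughout, $G$ has $n$ vertices and $k=n/\delta$.

The parameter was introduced by Chartrand, Jacobson, Lehel, Oellermann, Ruiz and Saba~\cite{CJLORS}. Extending work of Aigner and Triesch~\cite{AT}, Nierhoff~\cite{Nierhoff} showed that $s(G)\le n-1$ whenever $s(G)$ is finite and $n\ge4$. In 1987 Faudree and Lehel~\cite{FL} conjectured that $s(G)\le n/d+C$ for $d$-regular graphs with $d\ge2$. The generalized conjecture~\cite[Conjecture~2]{PW} asks for the same bound for arbitrary graphs, with the minimum degree in place of $d$. Bounds of order $n/\delta$ were developed in~\cite{FGKP,CL,Przybylo09}, and Kalkowski, Karo\'nski and Pfender~\cite{KKP} proved $s(G)\le6\lceil n/\delta\rceil$. After work on regular graphs~\cite{Przybylo22,PWshort}, the best general bounds are as follows.

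\begin{theorem}[Przyby\l o and Wei~\cite{PW}]\label{thm:PW}
Fix $0<\varepsilon<1/4$. There is $C_\varepsilon$ such that every graph with minimum degree $\delta\ge1$ and no isolated edge satisfies
$s(G)\le(n/\delta)(1+C_\varepsilon\delta^{-\varepsilon})+C_\varepsilon$.
In particular, $s(G)\le n/\delta+O_\varepsilon(1)$ if $\delta^{1+\varepsilon}\ge n$.
\end{theorem}

For fixed $\delta$ the error term here is linear in $n$.

The related problem of finding a spanning subgraph with a nearly uniform degree distribution was posed by Alon and Wei~\cite{AW}. It is studied for regular graphs in~\cite{FLP,MX,MPS,CTW}. Our concern is with edge weightings of graphs whose degrees are restricted only from below. The main result settles the generalized conjecture, which contains the regular one.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every $n$-vertex graph $G$ with minimum degree $\delta\ge1$ and no isolated edge satisfies
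\[
s(G)\le\frac n\delta+C.
\]
\end{theorem}

The case $\delta=1$ is Nierhoff's bound, and Theorem~\ref{thm:PW} covers $\delta\ge n^{5/6}$. The remaining degrees are covered by two theorems.

\begin{theorem}\label{thm:small}
There are $c,C>0$ such that $s(G)\le n/\delta+C$ whenever $2\le\delta\le n^c$.
\end{theorem}

\begin{theorem}\label{thm:large}
Fix $c>0$. If $n$ is large and $n^c\le\delta\le n^{5/6}$, then $s(G)\le\lceil n/\delta\rceil+3$.
\end{theorem}

The plan of the proof comes from Yu's work on induced-count discrepancy~\cite{Yu}, which develops a method of Naves, Pikhurko and Scott~\cite{NPS}. One takes a random object with the right expectations, shows that local switchings span all directions of error, and performs the corrections in a sparse reservoir. In~\cite{Yu} boundedly many statistics are corrected. Here each of about $n$ values may be used only once. The new ingredients are a weighting built digit by digit, a spanning lemma whose loss is polynomial in the number of digits, absorbers for the last sums, and a reduction of the random fluctuations when $\delta$ is near $\sqrt n$.

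Several other ideas are borrowed. The threshold rule below goes back to~\cite{FGKP} and is central in~\cite{Przybylo22,AW,PW}. Lemma~\ref{lem:conc} is a variant of the martingale concentration result of Fox, Luo and Pham~\cite{FLP}. Absorption is due to R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}, and Lemma~\ref{lem:pieces} uses the standard extraction of an expander, as in~\cite{KS}.

The \emph{threshold rule} gives each end of each edge a label in $[0,1]$, and declares an edge \emph{on} if its two labels add up to more than $1$. Suppose that $d$ ends at a vertex share a label, and that this label and the $d$ opposite labels are independent and uniform. Then the number of these edges that are on is uniform on $\{0,\ldots,d\}$.

Besides the inequalities of Chernoff, Hoeffding, Bernstein and McDiarmid, we use three results.
\begin{itemize}
\item Molloy and Reed~\cite{MR}, in the form stated in~\cite{EGJ}: for fixed $r$ and $0<\gamma<1$ and large $\Delta$, an $r$-uniform hypergraph with degrees at most $\Delta$ and codegrees at most $\Delta^\gamma$ is a union of $\Delta+\Delta^{1-(1-\gamma)/r}\log^5\Delta$ matchings.
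\item Freedman~\cite{Freedman}: a martingale with increments at most $a$ deviates by $t$, while its predictable quadratic variation is at most $v$, with probability at most $2\exp(-t^2/(2v+2at))$.
\item Warnke~\cite{Warnke}: let $F$ depend on $m$ independent variables. Suppose that changing one variable changes $F$ by at most $a$ when starting from a point of an event $\mathcal G$, and by at most $a'$ always. Then, for $0<\gamma\le1$,
\[
\Pp(|F-\E F|\ge t)\le2\exp\bigl(-t^2/(2m(a+\gamma a')^2)\bigr)+2m\gamma^{-1}\Pp(\mathcal G^c).
\]
\end{itemize}

Section~\ref{sec:small} proves Theorem~\ref{thm:small}. Section~\ref{sec:large} proves Theorem~\ref{thm:large} and deduces Theorem~\ref{thm:main}. Notation is local to each section.

\section{Upper bound for small minimum degree}\label{sec:small}

We make almost all sums distinct by a hypergraph matching, and place the rest using absorbers. Installing the absorbers distorts the distribution of the other sums, and a reservoir of switchings repairs it.

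In this section $2\le\delta\le n^c$. We choose $c$ so small that the finitely many factors $(\delta\log n)^{O(1)}$ below are at most $n^{10^{-6}}$. Call a vertex \emph{ordinary} if its degree is $\delta$, and let $X$ be the set of other vertices. A component is \emph{small} if $\delta\le5$ and it is $\delta$-regular of order at most $5^{21}$.

\begin{proposition}\label{prop:small}
Let $n$ be large. Suppose that $G$ has minimum degree at least $\delta$ and at most three small components of each isomorphism type. Let $o_v\ge0$ be integers that vanish at ordinary vertices, and put $K=\lceil k\rceil+2000$. Then there is $w:E(G)\to\{0,\ldots,K\}$ for which the numbers $o_v+w(v)$ are distinct.
\end{proposition}

From now on the offset $o_v$ is included in the sum at $v$. By giving weight zero to edges and deleting them, we may assume that every edge has an end of degree at most $\delta+1$. This can be done without changing $X$.

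\subsection{Digit weightings}

Put $W=\lfloor n^{0.9}\rfloor$, $\kappa=k-4W$ and $N=\kappa\delta$. Apply the threshold rule independently at each level $j\ge1$. At each vertex, a fixed set of $\delta$ ends shares a label at each level. At a vertex of $X$, one further end shares this label at level $1$. Apart from this, labels are independent and uniform. Let $H_j(e)$ indicate that $e$ is on at level $j$, and set
\[
\omega(e)=N\sum_{j\ge1}(\delta+1)^{-j}H_j(e)\in[0,\kappa].
\]
At an ordinary vertex, the level degrees are the base-$(\delta+1)$ digits of $\omega(v)/N$. Hence $\omega(v)$ is uniform on $[0,N]$. At a vertex of $X$, the ends with shared labels contribute a uniform variable on $[0,N(\delta+2)/(\delta+1)]$, and the remaining contributions are independent of it.

Choose $J$ with $M=N(\delta+1)^{-J}\in(n^{0.95}/(\delta+1),n^{0.95}]$. Divide $[0,N]$ into \emph{cells} of length $M$, indexed by $\Omega=\{0,\ldots,\delta\}^J$. The first $J$ levels determine the cell of an ordinary vertex. Its position in the cell is uniform and independent of those levels.

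\subsection{Local directions}

A \emph{switching} at an edge $e$ changes one $H_j(e)$ with $j\le J$. We use edges $uv$, with $u$ ordinary, of two kinds.
\begin{itemize}
\item[(a)] All neighbours of $u$ and of $v$ are ordinary. Both ends are \emph{counted}.
\item[(b)] We have $v\in X$. Only $u$ is counted.
\end{itemize}
Put $m=\delta-1$ and $\mathcal T=\{(a,b)\in\{0,\ldots,m\}^2:a+b\in\{m-1,m\}\}$. As a graph on $\{0,\ldots,m\}$, this is a path with a loop at one end.

\begin{lemma}\label{lem:types}
Let $uv$ be of kind \textup{(a)}, and fix a level, a state of $uv$ and $(a,b)\in\mathcal T$. With probability at least $\delta^{-O(1)}$, the edge has this state, and exactly $a$ other edges at $u$ and $b$ other edges at $v$ are on.
\end{lemma}

\begin{proof}
Assume $a\le b$. Put $a'=m-b\in\{a,a+1\}$ and $\theta=(a+1/2)/(m+2)$. Require the labels $x_u,x_v$ to be within $\delta^{-2}/100$ of $\theta,1-\theta$, with the prescribed sign of $x_u+x_v-1$. This has probability $\delta^{-O(1)}$.

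The points $1-x_v<1-x_u$ cut $[0,1]$ into three intervals of length at least $1/(3\delta)$. It suffices that the $m$ other neighbours of $u$, and likewise those of $v$, have $a'$, $m-a-a'$ and $a$ labels in these intervals, from left to right. Split these three numbers, proportionally up to rounding, between common and private neighbours. This prescribes three independent multinomial vectors, each within $O(1)$ of its mean. Each prescribed vector is $O(1)$ unit steps from a mode, and so has probability at least $\delta^{-O(1)}$.
\end{proof}

\begin{lemma}\label{lem:span}
There is $\gamma\ge(\delta J)^{-O(1)}$ with the following property. Let $uv$ be of kind \textup{(a)} or \textup{(b)}, and let $\epsilon:\Omega\to\mathbb R$ have sum zero and $\|\epsilon\|_\infty\le\gamma/|\Omega|$. There is a randomized rule which makes at most one switching at $uv$ and changes the expected number of counted ends in each cell $z$ by exactly $\epsilon(z)$. It depends only on the states, at the first $J$ levels, of the edges at the counted ends.
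\end{lemma}

\begin{proof}
The attainable changes form a compact convex set. For $\psi:\Omega\to\mathbb R$, let $\Delta_j$ be the change in the sum of $\psi$ over the counted ends caused by the switching at level $j$. The support function of the set is $\E\max\{0,\Delta_1,\ldots,\Delta_J\}\ge J^{-1}\sum_j\E(\Delta_j)_+$. By separation, it suffices to show that this is at least $\gamma\avg|\psi-\avg\psi|$.

Write a cell as $(y,a)$, where $a$ is its $j$th digit, and put $\eta_j(y,a)=\psi(y,a+1)-\psi(y,a)$. Resampling one digit at a time gives
\[
\avg|\psi-\avg\psi|\le\sum_j\sum_{a=0}^m\avg_y|\eta_j(y,a)|.
\]
It is therefore enough to prove
\begin{equation}\label{eq:gain}
\E(\Delta_j)_+\ge\delta^{-O(1)}\sum_{a=0}^m\avg_y|\eta_j(y,a)|.
\end{equation}
In case (b), each state of $uv$ occurs together with $a$ other on-edges at $u$ with probability at least $(\delta+1)^{-2}$. This gives~\eqref{eq:gain}. In case (a), Lemma~\ref{lem:types}, applied to both states, gives
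\begin{equation}\label{eq:both}
\E(\Delta_j)_+\ge\delta^{-O(1)}\sum_{(a,b)\in\mathcal T}\E|\eta_j(y_u,a)+\eta_j(y_v,b)|,
\end{equation}
where $y_u,y_v$ are the other digits of $u,v$.

For an exchangeable pair $(\xi,\xi')$ and $0<\theta\le2$, consider the inequality
\begin{equation}\label{eq:frustration}
\E(\phi(\xi)+\phi(\xi'))^2\ge\theta\,\E\phi(\xi)^2\qquad\text{for all }\phi.
\end{equation}
It says that the associated reversible Markov kernel has least eigenvalue at least $-1+\theta/2$. Eigenvalues multiply under products, so~\eqref{eq:frustration} passes to independent products with the same $\theta$.

It holds with $\theta=\delta^{-O(1)}$ for a uniform element of $\mathcal T$. Indeed, following the path to its loop writes each $2\phi(a)$ as a signed sum of $O(\delta)$ terms $\phi(a')+\phi(b')$ with $(a',b')\in\mathcal T$. The same argument applies to the pair of digits of $u,v$ at any other level. This pair is exchangeable, and by Lemma~\ref{lem:types} it takes each value in $\mathcal T\cup(\mathcal T+(1,1))$ with probability at least $\delta^{-O(1)}$. Thus~\eqref{eq:frustration} holds for $((y_u,a),(y_v,b))$ with $(a,b)$ uniform in $\mathcal T$.

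Finally, put $\chi_t(x)=\operatorname{sgn}(x)\mathbf1_{\{|x|>t\}}$. Then
\[
|x+x'|=\int_0^\infty|\chi_t(x)+\chi_t(x')|\,dt\ge\frac12\int_0^\infty(\chi_t(x)+\chi_t(x'))^2\,dt.
\]
Apply~\eqref{eq:frustration} to $\chi_t\circ\eta_j$ and integrate. With~\eqref{eq:both}, this proves~\eqref{eq:gain}.
\end{proof}

\subsection{The reservoir and the absorbers}

Put $\eta=n^{-0.001}$. In the \emph{loose case} $|X|\ge\eta n$, set $p=\eta/(4\delta)$ and $A=\varnothing$. No absorbers are needed in that case. In the \emph{tight case} $|X|<\eta n$, set $p=n^{-10^{-5}}$ and $r=100\delta$.

\begin{lemma}\label{lem:absorbers}
In the tight case there are a set $A$ of $pn+O(\delta)$ ordinary vertices and a set $\mathcal R$ of $n/\delta^{O(1)}$ edges of kind \textup{(a)} or \textup{(b)} with the following properties. Every component of $G-A$ has at least three vertices. The counted ends of $\mathcal R$ are distinct, and have distance more than $3$ from $A$ in $G-X$. One of the following holds.
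\begin{itemize}
\item[\textup{(P)}] The set $A$ is a union of disjoint four-vertex paths with no edges between them, and $r$ divides their number.
\item[\textup{(S)}] The set $A$ is independent and is partitioned into bunches of $4r$ vertices. Each bunch has a common neighbour in $X$, its anchor. Either all bunches have the same anchor, or no anchor serves more than one per cent of them.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that at least $n/2$ vertices have distance more than $20$ from $X$. Choose $n/\delta^{O(1)}$ of them, outside small components, at mutual distance more than $100$ in $G-X$. Half of them supply the edges of $\mathcal R$. Near each of the others we find a four-vertex path whose deletion leaves no component of order at most two. Taking the required number of these paths gives (P).

For $\delta\ge6$ any four-vertex path will do. For $\delta\le5$ the chosen vertex starts a shortest path $v_0\ldots v_{20}$. Try $v_5\ldots v_8$, and suppose that it cuts off a component $Y$ of order at most two. Then $Y$ avoids the shortest path. A vertex off that path has its neighbours on the path within three consecutive positions, and each interior $v_i$ has $\delta-2$ neighbours off the path. Hence $\delta\in\{3,4\}$. Let $v_j$ be the last neighbour of $Y$. We claim that $v_{j-1}\ldots v_{j+2}$ works.

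If $\delta=3$, such a component is adjacent to three or four consecutive path vertices. Thus $Y$ uses the only outside edges of $v_{j-2},v_{j-1},v_j$, and no such component attaches within $v_{j-1},\ldots,v_{j+2}$. If $\delta=4$, such a component is an edge, each end of which sees three consecutive path vertices. Thus $Y$ uses both outside edges of $v_{j-1}$ and one of $v_j$. A new component would need two more at $v_j$. This proves the claim.

In the remaining case, $n/\delta^{O(1)}$ ordinary vertices have a neighbour in $X$. Protect two neighbours of each vertex of $X$. Choose $n/\delta^{O(1)}$ unprotected ordinary neighbours of $X$ at mutual distance more than $100$ in $G-X$. Half of them supply $\mathcal R$. Assign each of the others to a neighbour in $X$ and form bunches, losing at most $4r|X|$ vertices.

We need $t=\lfloor pn/(4r)\rfloor$ bunches, and more than $10^4t$ are available. If one anchor has $t$ bunches, use it alone. Otherwise we can choose $t$ bunches with at most $t/100$ from each anchor. In $G-A$, every vertex of $X$ keeps two neighbours. A component of order at most two would therefore be ordinary and attached to a single $u\in A$. This forces $\delta=2$ and a triangle through $u$, which is impossible because $u$ has a neighbour in $X$.
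\end{proof}

A \emph{domino} is a set $\{2j,2j+1\}$. In the tight case, split $I=\{0,\ldots,\delta K\}$, except for at most one element, into consecutive \emph{blocks} $I_1,\ldots,I_r$ of nearly equal length, each a union of dominoes. Let $I_i^+$ be the union of $I_i$ and its neighbouring blocks. Put $\omega_i=\lfloor\min I_i^+/\delta\rfloor$ for $i\le r/2$, and $\omega_i=\lceil\max I_i^+/\delta\rceil$ otherwise.

The \emph{absorbers} are the paths in (P) and the vertices of $A$ in (S). Divide them equally into $r$ classes, with four vertices of each bunch in each class in case (S). Give weight $\omega_i$ to every edge meeting an absorber of class $i$.

In case (S), an absorber of class $i$ can take any sum in $I_i^+$ by changing the edge to its anchor by at most $K/10$. The change is upwards for $i\le r/2$ and downwards otherwise. The classes $i>r/2$ keep the sum of every anchor above $\delta K$.

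In case (P), a path of class $i$ can take any four sums $x_1<x_2<x_3<x_4$ in $I_i^+$ with $x_1+x_4=x_2+x_3$. We call such a set a \emph{quadruple}. For $i\le r/2$, raise the three path edges, in order, by
\[
x_1-\delta\omega_i,\qquad x_2-x_1,\qquad x_3-\delta\omega_i.
\]
The sums become $x_1,x_2,x_4,x_3$, and no other sum changes. The case $i>r/2$ is symmetric.

Let $V^*=V(G)$ in the loose case, and $V^*=V(G)\setminus(X\cup A)$ in the tight case. In the tight case we modify $\omega$ twice. First, every edge of $G-A$ at an ordinary neighbour of $A$ receives an independent weight with the symmetric triangular density on $[0,\kappa]$. Call the ordinary ends of these edges \emph{touched}. There are at most $pn\delta^{O(1)}$ touched vertices, and each has a sum whose density is at most $2/\kappa$ and is $4/\kappa^2$-Lipschitz.

Second, let $\mu(z)$ be the expected number of touched vertices in the cell $z$. Then $\mu(z)\le pn\delta^{O(1)}/|\Omega|$. Apply Lemma~\ref{lem:span} to each edge of $\mathcal R$, with $\epsilon=(\avg\mu-\mu)/|\mathcal R|$. Now all cells contain the same expected number of vertices of $V^*$.

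In both cases, give each edge $e$ of $G-A$ the integer weight $\lfloor\omega(e)\rfloor+W+U_e$, where the $U_e$ are independent and uniform on $\{1,\ldots,W\}$. Let $g_v$ be the resulting sum at $v$.

\begin{lemma}\label{lem:load}
For all but $n^{0.96}$ integers $x$,
\begin{equation}\label{eq:load}
\sum_{v\in V^*}\ \max_{|y-x|\le2W}\Pp(g_v=y)\le(1-p)(1+n^{-0.04}).
\end{equation}
For every $x$, the left side is at most $3$.
\end{lemma}

\begin{proof}
Let $v$ be ordinary, and let $\rho_v$ be the density of its sum before rounding. Averaging over one $U_e$ at $v$ shows that the maximum in~\eqref{eq:load} is at most $(1+O(\delta/W))\sup_{|z-x|\le5\delta W}\rho_v(z)$.

In the loose case, the same argument applies at $v\in X$ after conditioning on the contributions from unshared labels. It gives the bound $(1+O(\delta/W))(\delta+1)/((\delta+2)N)$. Since $n/N=1+O(\delta n^{-0.1})$ and $\eta/(\delta+2)\ge2p$, inequality~\eqref{eq:load} holds for every $x$.

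In the tight case, $\rho_v$ is constant on each cell if $v$ is untouched. Otherwise it varies by at most $4M/\kappa^2$ on a cell. The average of $\sum_v\rho_v$ over each cell is at most $(n-|A|)/N$. This proves~\eqref{eq:load} unless $x$ is within $O(\delta W)$ of an endpoint of a cell, which excludes at most $n^{0.96}$ integers. The last assertion follows from the bounds on the individual densities.
\end{proof}

\subsection{Packing and absorption}

Choose each domino in $\mathbb Z$ independently with probability $p$, and let $P$ be the union of the chosen dominoes. By McDiarmid's inequality and a union bound, the following hold with high probability.
\begin{itemize}
\item[(D1)] For any two integers $b,b'$ in $\bigcup_v[o_v,o_v+nK]$, at least $p^2K/2$ values $t\in\{0,\ldots,K\}$ have $b+t,b'+t\in P$.
\item[(D2)] In the tight case, $|P\cap I_i|=p|I_i|+O(n^{0.6})$ for every $i$.
\end{itemize}
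One further property of $P$ appears in Lemma~\ref{lem:quadruples}.

\begin{lemma}\label{lem:packing}
The edges of $G-A$ can be given weights in $\{0,\ldots,K\}$ so that the sums outside $A$ are distinct. In the tight case, these sums meet only $O(\eta n)$ dominoes of $P$, and only $O(\eta n)$ unused elements of $I$ lie outside the unused dominoes of $P$.
\end{lemma}

\begin{proof}
Take a spanning star forest of $G-A$ with no isolated vertex. Split each star into \emph{parts}: a central part, consisting of the centre and one or two leaves, and pairs of further leaves. For $t\in\{1,\ldots,W\}$, the $t$th \emph{placement} of a central part adds $t$ to each of its star edges. The $t$th placement of a pair adds $t$ to one star edge and $-t$ to the other. A placement changes the sum of each vertex $v$ of its part to $g_v+\lambda_vt$, where $\lambda_v\in\{1,-1,2\}$, and changes no other sum.

Regard the shared labels at one vertex as one random variable, and the unshared labels at one edge end as another. Together with the other random choices, there are $O(\delta n)$ independent variables, each affecting at most $\delta^{O(1)}$ sums. By McDiarmid's inequality, each count in the next paragraph is within $n^{0.55}$ of its mean with high probability.

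For two vertices of a part, some edge of $G-A$ meets exactly one of them. Hence any given linear relation between their sums, with nonzero coefficients, has probability at most $1/W$. It follows that at most $n^{0.6}$ parts contain vertices $u\ne v$ with $|g_u-g_v|\le1$; call these parts \emph{bad}. It also follows that any two integers are used together by at most $n^{0.6}$ placements. Finally, by Lemma~\ref{lem:load}, an integer satisfying~\eqref{eq:load} is used by at most $(1-p)(1+n^{-0.04})W+n^{0.55}$ placements of parts inside $V^*$, and any integer by at most $4W$. Fix such an outcome.

Suppose that a one-edge star has equal sums at its ends. Add $1$ or $2$ to another edge of $G-A$ at one of its ends. One of these two choices creates no new equality in a one-edge star at the other end of that edge. Repeat until no equality remains, and declare bad all parts whose sums have changed. There are still $O(n^{0.6})$ bad parts.

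We now form a $4$-uniform hypergraph. Each placement of a non-bad part inside $V^*$ gives a hyperedge, consisting of the part and its new sums. If the part has two vertices, add a private dummy vertex, which is deemed to lie in $P$ with probability $p$. Delete a hyperedge if it meets $P$, uses an integer violating~\eqref{eq:load}, or has two sums in one domino. The last condition removes $O(1)$ placements of each part.

Apply McDiarmid's inequality to the choice of $P$. One domino affects $O(1)$ placements of a given part, and $O(n^{0.6})$ placements through a given integer outside that domino. Thus, with high probability, all degrees are at most
\[
\Delta=(1-p)^3(1+2n^{-0.04})W.
\]
If there are $m_0$ parts inside $V^*$, the number of hyperedges is at least $(m_0-O(n^{0.96}))\Delta$. Codegrees are at most $\Delta^{0.7}$. The Molloy--Reed theorem gives a matching covering all but $n^{0.97}$ of these $m_0$ parts. Perform its placements.

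In each star with an unplaced part, withdraw the placement of the central part, and also that of one other part if there is one. The number of unplaced vertices outside $A$ is now $O(n^{0.97})$ in the loose case and $O(\eta n)$ in the tight case. In both cases it is $o(p^2K)$.

Treat these stars in turn. Choose the weight at each unplaced leaf so that its sum is an unused element of $P$, and place the last leaf together with the centre. Property (D1) allows this, provided that the last leaf and the centre do not have identical sums. We have ensured this for one-edge stars. For other stars it excludes one value at the preceding leaf.

In the tight case the retained placements use $(1-p)n-O(\eta n)$ elements of $I\setminus P$. The last assertion follows from (D2).
\end{proof}

\begin{lemma}\label{lem:quadruples}
In the tight case, $P$ may be chosen so that the unused elements of each block, apart from at most $14$, can be partitioned into quadruples.
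\end{lemma}

\begin{proof}
Call an unused element a \emph{hole} if it is not in an unused domino of $P$. Among any $13$ holes in a block there are $x_1<x_2<x_3<x_4$ congruent modulo $4$. Let $y$ be in the middle third of the block and in the same residue class, and put $y_i=y+4i$. Write $\{y_i,\bar y_i\}$ for the domino containing $y_i$. Then $x_i+\bar y_i\equiv1\pmod4$, so some domino $D_i$ of the block has sum $x_i+\bar y_i$. If these eight dominoes are distinct and avoid the $x_i$, then the four holes and the eight dominoes split into the five quadruples
\[
\{x_i,\bar y_i\}\cup D_i\quad(1\le i\le4),\qquad\{y_1,y_2,y_3,y_4\}.
\]

The eight dominoes are distinct for all but $O(1)$ values of $y$, and any fixed domino occurs for $O(1)$ values of $y$. By McDiarmid's inequality and a union bound, with high probability every choice of $x_1,\ldots,x_4$ has $\Omega(p^8K)$ values of $y$ for which all eight lie in $P$. Since $p^8K/(\eta n)\to\infty$, we can remove holes greedily in this way, always using unused dominoes, until at most $12$ remain. Any two of the remaining dominoes form a quadruple.
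\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
In the loose case Lemma~\ref{lem:packing} is enough. In the tight case, at least $|A|+2000\delta$ elements of $I$ are unused, and each block contains $pn/r+O(\eta n)$ of them.

In case (P), Lemma~\ref{lem:quadruples} wastes at most $1400\delta+1$ elements, so there are at least as many quadruples as absorbers. List the absorbers by class and the quadruples by block, and match them in order. Since $r\eta n=o(pn/r)$, an absorber of class $i$ receives a quadruple in $I_i^+$. All sums can now be made distinct.

In case (S), match absorbers to unused elements in the same way. This changes the sums of the anchors. They remain above $\delta K$, so they can coincide only with other sums on $X$. Let $\mathcal O$ be the current set of sums on $X$; then $|\mathcal O|\le\eta n$.

If there is only one anchor, choose an element that is still unused, say in $I_i$. Moving different absorbers of class $i$ to it gives different sums at the anchor. One of these avoids $\mathcal O$, and we are done.

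Otherwise choose the matching with the fewest coinciding pairs. Suppose that an anchor with sum $h$ is in such a pair, and let $x$ be the sum of one of its absorbers of class $1$. Choose two bunches whose anchors differ from each other and from this anchor, and let their anchors have sums $h_1,h_2$. Let $y,y'$ be the sums of two designated class-$1$ absorbers of the first bunch. Let $z$ be the sum of any of the four class-$1$ absorbers of the second. Exchange $x$ with $y$, and $y'$ with $z$. The three anchors receive the sums
\[
h+y-x,\qquad h_1+x-y+z-y',\qquad h_2+y'-z.
\]
If there are $t$ bunches, at least $0.9t^2$ ordered pairs of bunches are available. At most $9|\mathcal O|t$ of them put one of these sums in $\mathcal O$ for some $z$. To see this, fix the second bunch when considering the first and third sums, and fix the first bunch when considering the second. Since $|\mathcal O|=o(t)$, some pair avoids $\mathcal O$ for all four choices of $z$. Each equality between two new sums excludes at most one $z$. We can therefore reduce the number of coinciding pairs, a contradiction.
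\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We first show that four copies of a small component, of order $q$ say, can take any $4q$ consecutive integers as their sums. If the component is not bipartite, distribute the $2q$ odd integers so that each copy receives an even number of them. If it is bipartite, its sides have equal size at least two, and we need equal totals on the two sides. Use runs of four consecutive integers, each split into two pairs with equal totals. If the sides have odd size, also use two translates of
\[
1+5+6=2+3+7,\qquad4+11+12=8+9+10.
\]
If the interval begins at $z$, give every edge weight $\lfloor z/\delta\rfloor$. The remaining errors are bounded and satisfy the parity or balance condition. They are corrected by bounded integer changes on a spanning tree, together with an odd cycle in the non-bipartite case.

Remove small components four isomorphic copies at a time, and give them consecutive intervals starting at a large constant. If they have $n_1$ vertices in total, their weights lie in $\{1,\ldots,a\}$ with $a\le n_1/\delta+O(1)$. Give the rest of the graph weights $a+1+w(e)$. Its sums then exceed $\delta a$. If the rest is large, choose $w$ by Proposition~\ref{prop:small} with $o_v=(a+1)(d_v-\delta)$. If it has bounded order $n_2$, choose $w$ at random from $n_2^2$ values. Two given sums agree with probability at most $n_2^{-2}$, so some choice works.
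\end{proof}

\section{Upper bound for large minimum degree}\label{sec:large}

Here two levels of the threshold rule suffice. We assign distinct targets close to the random sums, and realize them by flows in expanding pieces. Each piece imposes one linear condition on its targets, which we meet by exchanging or moving targets.

Assume $n^c\le\delta\le n^{5/6}$, and put $K=\lceil k\rceil+3$, $k'=n/(\delta+1)$ and $\Lambda=10^6$. Let $L=(\log n)^b$ for a large absolute constant $b$. The notation $\tO(\cdot)$ hides a power of $\log n$ that does not depend on $b$. We distinguish two ranges:
\[
\begin{array}{lll}
\text{upper range: }\delta\ge\sqrt n/L,&\tau=1,&q=L^{60};\\[2pt]
\text{lower range: }\delta<\sqrt n/L,&\tau=\lfloor k/(2\delta)\rfloor,&q=\log^2n.
\end{array}
\]
The number $\tau$ is the amount by which a flow may change an edge. Put
\[
\beta=\frac1{100\log_2n},\qquad
S=\left\lfloor\frac{\beta\tau\delta}{10^4}\right\rfloor,\qquad
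T=\left\lfloor\frac{\tau\delta\min\{1,\tau\delta/k\}}{\sqrt L}\right\rfloor.
\]
Then $T=\max\{k,\delta\}n^{o(1)}$ and
\begin{equation}\label{eq:ST}
S\min\{1,S/k\}\ge T\sqrt L/\tO(1).
\end{equation}
In the upper range $T\ge\sqrt nL^{-4}$. In the lower range $\max\{\delta,\sqrt{nL}/10\}\le T\le k/\sqrt L$. An event is \emph{typical} if it fails with probability at most $n^{O(1)}e^{-q}$. We use only polynomially many typical events.

\subsection{Centered statistics}

A vertex is \emph{light} if its degree is at most $\Lambda\delta$, and is a \emph{hub} otherwise. Repeatedly give weight $1$ to an edge whose ends both have degree more than $\Lambda\delta$, and delete it. The names light and hub are kept, but $d_v$ now denotes the remaining degree. There are $O(n\delta)$ edges left. A hub is \emph{giant} if $d_v>n^{0.3}\delta$, so there are $O(n^{0.7})$ giants.

The edge ends at a light vertex form one \emph{bundle}. Split those at a hub into bundles of size between $\Lambda\delta$ and $2\Lambda\delta$. There are $O(n)$ bundles, and two are adjacent if they contain the ends of an edge. At level one, the ends in a bundle $u$ share an independent uniform label $x_u$. The bundle is \emph{low} if $x_u<1/2$, and \emph{high} otherwise. Let $D_v$ be the number of edges at $v$ that are on at level one. It is a sum of independent uniform variables, one for each bundle of $v$.

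At level two, $\lambda_v\delta$ ends at $v$ share a label $t_v$, and all other ends have independent labels. Here $\lambda_v=d_v/\delta$ if $v$ is light and $d_v\ge3\delta/2$, and $\lambda_v=1$ otherwise. Let $w(e)$ be an independent unbiased integer rounding of
\[
2+k'H_1(e)+(k'/\delta)H_2(e)\in[2,k+2],
\]
where $H_j$ indicates the edges that are on at level $j$. Define the \emph{nominal sum}
\[
g_v=o_v+k'(D_v+\lambda_vt_v),\qquad
o_v=2d_v+\frac{k'(d_v-\lambda_v\delta)}{2\delta}+\#\{\text{deleted edges at }v\}.
\]
Hoeffding's inequality shows that, typically,
\begin{equation}\label{eq:nominal}
|w(v)-g_v|\le\frac{Td_v}{\Lambda\delta}\ \text{ for all }v,\qquad D_v\ge d_v/5\ \text{ for all giants}.
\end{equation}
For light $v$, the density of $g_v$ is at most $\lceil\lambda_v\rceil/(\lambda_vk'(d_v+1))$. This is at most $1/n$, and at most $0.8/n$ if $d_v>2\delta$. For a hub the density is at most $2/(\Lambda n)$. On $[\Lambda n/10,\infty)$ every density is at most $40/(\Lambda n)$, since a light vertex reaching this range has degree at least $\Lambda\delta/20$.

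\begin{lemma}\label{lem:conc}
Let $Z=\sum_{v\in U}\phi_v(D_v)$, where $0\le\phi_v\le1$ and each $v\in U$ has at most $s$ bundles. Typically,
\[
|Z-\E Z|\le q^6\bigl(\sqrt{s\,\E Z}+s\bigr),\qquad\text{and hence}\qquad Z\le2\E Z+2q^{12}s.
\]
\end{lemma}

\begin{proof}
Expose the bundles in decreasing order of $|x_u-1/2|$, revealing only which bundle is next and whether it is low or high. The order is uniform and the sides are independent. An edge is on exactly when its earlier bundle is high. Let $P_v$ be the conditional expectation of $\phi_v(D_v)$, and let $M_i=\sum_vP_v$ after $i$ steps.

Suppose that an unexposed bundle $u$ of $v$ has $h$ exposed high neighbours and $r_u$ unexposed neighbours. Its final on-degree is uniform on $\{h,\ldots,h+r_u\}$, independently of the other bundles of $v$. Let $P_u^-$ and $P_u^+$ be the values $P_v$ would take if $u$ were exposed next, as low or high. Put $\alpha_u=P_u^-+P_u^++P_v\le3$, and put $\alpha_u=0$ if $v\notin U$. Exposing a neighbour of $u$ removes one endpoint of the interval, and so changes $P_v$ by at most $\alpha_u/r_u$. Thus exposing $u$ changes $M_i$ by at most
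\begin{equation}\label{eq:increment}
\alpha_u+\sum_{u'\sim u,\ u'\text{ unexposed}}\alpha_{u'}/r_{u'}.
\end{equation}

Typically~\eqref{eq:increment} is always $O(q)$. Indeed, let $\rho$ be the proportion of unexposed bundles. If $\rho\delta\ge100q$, all $r_u$ are within a factor two of their means. Otherwise all $r_u$ are $O(q)$.

When $m$ bundles remain, the average of~\eqref{eq:increment} is at most $(2/m)\sum_u\alpha_u$. The terms $P_v$ contribute at most $2sM_i/m$ to this. The terms $P_u^\pm$ contribute four times the expected value of $P_v$ just after the next exposure, where $v$ owns the exposed bundle. Each $P_v$ is a martingale, and $v$ owns at most $s$ bundles. Hence the conditional expectation of the total variation of $M$ after step $i$ is $O(sM_i\log n)$.

Put $\mu=2\E Z+q^8s$. Stop when $M_i>\mu$ or the bound on~\eqref{eq:increment} fails. Before stopping, the expected remaining variation is at most some $\ell=O(s\mu\log n)$. Repeated use of Markov's inequality shows that the sum of the conditional expected absolute increments exceeds $3j\ell$ with probability at most $2^{-j}$. So typically the predictable quadratic variation is $O(q^2\ell)$. By Freedman's inequality, the stopped martingale typically stays within $q^2\sqrt{s\mu}<\mu/4$ of $\E Z$. In particular it never exceeds $\mu$, and the lemma follows.
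\end{proof}

For light $v$ put $\phi_{v,y}(D)=\Pp(g_v\le y\mid D_v=D)$, and let $Z_y=\sum_{v\text{ light}}\phi_{v,y}(D_v)$. Its fluctuations may have order $\sqrt n$, which can exceed $T$ in the upper range. The next lemma shows that much smaller errors are not too unlikely.

\begin{lemma}\label{lem:balance}
The event that $|Z_y-\E Z_y|\le T/10$ for all integers $y$ has probability $1-o(1)$ in the lower range, and at least $\exp(-L^{52})$ in the upper range.
\end{lemma}

\begin{proof}
Only $-n\le y\le3\Lambda n$ need be considered. In the lower range Lemma~\ref{lem:conc} gives an error $\tO(\sqrt n)$, which suffices. Consider the upper range, and put $\epsilon=n^{-0.01}$.

We first replace $Z_y$ by a sum of independent terms. Let $\chi$ be a fixed smooth nondecreasing function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put
\[
\varphi_v(D)=\chi\bigl((y-o_v-k'D)/(\epsilon n)\bigr),\qquad Z'_y=\sum_{v\text{ light}}\varphi_v(D_v).
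\]
The function $\phi_{v,y}-\varphi_v$ is supported on $O(\epsilon\delta)$ values of $D$. Apply Lemma~\ref{lem:conc} to its positive and negative parts. Typically, $Z_y-Z'_y$ is within $n^{0.496}$ of its mean.

Identify each light vertex with its bundle. For every bundle $u$, define
\[
\psi_{u,y}(x)=\mathbf1_{\{u\text{ light}\}}\varphi_u(d_ux)-\sum_{v\sim u,\ v\text{ light}}\frac{\varphi_v(d_v(1-x))}{d_v}.
\]
We have $\varphi_v'=O((\epsilon\delta)^{-1})$ and $\varphi_v''=O((\epsilon\delta)^{-2})$. By Hoeffding's inequality, with probability $1-\exp(-n^{0.01})$ the following hold for all bundles $u$ and all $x\in[0,1]$. The number of neighbours $v$ of $u$ with $x_v>1-x$ is within $n^{0.01}\sqrt\delta$ of its mean. Also
\[
\sum_{v\sim u,\ v\text{ light}}\varphi_v'(d_vx_v)\mathbf1_{\{x_v>1-x\}}
=\sum_{v\sim u,\ v\text{ light}}\frac{\varphi_v(d_v)-\varphi_v(d_v(1-x))}{d_v}
+O\Bigl(\frac{n^{0.01}}{\epsilon\sqrt\delta}\Bigr).
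\]
On this event, Taylor's theorem shows that changing one label changes $Z'_y-\sum_u\psi_{u,y}(x_u)$ by $O(n^{0.01}\epsilon^{-2}\delta^{-1/2})\le n^{-0.2}$. By Warnke's inequality, this difference is typically within $n^{0.31}$ of its mean. It remains to control
\[
\Psi_y=\sum_u\bigl(\psi_{u,y}(x_u)-\E\psi_{u,y}(x_u)\bigr).
\]

Put $g=L^{10}$, $m=L^{40}$ and $B=L^{50}$, rounded to integers. Divide $[0,1]$ into $g$ equal intervals. Let $\bar\psi_{u,y}(x)$ be the average of $\psi_{u,y}$ over the interval containing $x$, and define $\bar\Psi_y$ correspondingly. Each $\psi_{u,y}$ is bounded and has bounded variation. Each $\bar\psi_{u,y}(x)$ is $O(g/n)$-Lipschitz in $y$.

Take a grid of $O(m)$ values of $y$, with spacing $n/m$. Partition the bundles into $B$ nearly equal groups, and sample the labels of each group $g$ times independently. Each sample contributes a vector to $\bar\Psi$ on the grid. With probability at least $1/2$, all these vectors have supremum norm $\tO(\sqrt{n/B})$, and the sum over groups of their averages has norm $\tO(\sqrt{n/g})$.

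By the Shapley--Folkman lemma~\cite{Starr}, the latter vector is a sum of convex combinations, one for each group, of which all but $O(m)$ use a single sample. Choosing a sample at random in the remaining groups adds an error $\tO(\sqrt{mn/B})$. Thus one of the $g^B$ combinations has $|\bar\Psi_y|=\tO(\sqrt nL^{-5})$ on the grid. Every combination has the original distribution, so this event has probability at least $g^{-B}/2$.

By Hoeffding's inequality, outside an event of probability $o(g^{-B})$, two more statements hold for every integer $y$. First, $\bar\Psi_y$ differs from its value at the nearest grid point by
\[
O\bigl((g/m)\sqrt{nB\log n}\bigr)=\tO(\sqrt nL^{-5}).
\]
Second, the oscillations of the functions $\psi_{u,y}$ on the intervals containing $x_u$ have sum $O(n/g)$. These events depend only on which intervals contain the labels. Given the intervals, Hoeffding's inequality yields $|\Psi_y-\bar\Psi_y|=\tO(\sqrt{n/g})$ for all $y$ with probability at least $1/2$.

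Hence $\max_y|\Psi_y|=\tO(\sqrt nL^{-5})=o(T)$ with probability at least $g^{-B}/8$. This exceeds $2\exp(-L^{52})$ and is much larger than the failure probabilities of the typical events above.
\end{proof}

The event in Lemma~\ref{lem:balance} holds together with all our typical events with positive probability. On their intersection, every interval $I$ satisfies
\begin{align}
\#\{v\text{ not giant}:g_v\in I\}&\le|I|+T,\label{eq:count}\\
\#\{v\text{ not giant}:g_v\in I\}&\le|I|/5000+T\qquad\text{if }I\subseteq[\Lambda n/10,\infty).\label{eq:sparse}
\end{align}
To see this, condition on level one, so that the $t_v$ make the nominal sums independent. For the light vertices in~\eqref{eq:count}, Lemma~\ref{lem:balance} controls the conditional mean. By Lemma~\ref{lem:conc} only $O(k)$ indicators are undetermined, so Bernstein's inequality adds $o(T)$. For the hubs in~\eqref{eq:count}, and for~\eqref{eq:sparse}, use Lemma~\ref{lem:conc} with $s=n^{0.3}$ and then Chernoff's inequality. The count is at most four times its mean plus $o(T)$, and the density bounds apply.

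\subsection{Pieces and local directions}

We choose a bipartite graph $\Gamma$ whose edges can change by $\tau$ in either direction. In the upper range, put $V_3=V(G)$ and start from all edges.

In the lower range, first reveal only which labels exceed $1/2$. Let $V_3$ consist of the vertices that have $t_v>1/2$ and at least half of their edge ends in low bundles. Start from the edges inside $V_3$ with both level-one labels below $1/2$ and both level-two labels above $1/2$. Their weight is a rounding of $2+k'/\delta$. A vertex of $V_3$ has at least $d_v/64$ such edges in expectation, and typically at least $d_v/100$.

In either range, take a maximum cut to obtain a bipartite graph $\Gamma$ on $V_3$ with $d_\Gamma(v)\ge d_v/200$. Write $\vol(U)=\sum_{v\in U}d_\Gamma(v)$, and let $e(U)$ count the edges of $\Gamma$ inside $U$.

\begin{lemma}\label{lem:pieces}
There are disjoint subsets of $V_3$, called pieces, with the following properties.
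\begin{itemize}
\item[\textup{(i)}] Each vertex $v$ of a piece has at least $\beta d_\Gamma(v)$ neighbours in it.
\item[\textup{(ii)}] Let a piece $Q$ have sides $A,B$. Let $a_v$ be integers with $|a_v|\le\beta\tau d_\Gamma(v)$ and $\sum_Aa_v=\sum_Ba_v$. Then the $a_v$ are the sums of an integer weighting of $\Gamma[Q]$ with absolute values at most $\tau$.
\item[\textup{(iii)}] The other vertices of $V_3$ can be ordered so that each has fewer than $d_\Gamma(v)/25$ later neighbours.
\end{itemize}
\end{lemma}

\begin{proof}
Repeatedly remove an inclusion-minimal nonempty set $Q$ with $e(Q)\ge\beta\vol(Q)\log_2\vol(Q)$. Minimality shows that every partition $Q=Q_1\cup Q_2$ into nonempty sets has at least
\[
\beta\sum_{i=1}^2\vol(Q_i)\log_2\frac{\vol(Q)}{\vol(Q_i)}\ge\beta\min_i\vol(Q_i)
\]
crossing edges. If $Q_1=\{v\}$, then $e(Q_1)=0$, and the same calculation gives (i). Direct all edges from $A$ to $B$. The displayed bound is then the cut condition for an integer flow with capacity $\tau$ in either direction, which gives (ii). Every nonempty set $U$ of remaining vertices has $e(U)<\vol(U)/50$. So it contains a vertex with fewer than $d_\Gamma(v)/25$ neighbours in $U$, which gives (iii).
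\end{proof}

By (i), there are $\tO(k)$ pieces, each has $\vol(Q)\ge\delta^2/\tO(1)$, and each $v\in Q$ has $d_v\le\tO(\vol(Q)/\delta)$. Call a piece \emph{light} if at least half of its edges join two light vertices. Each side then contains at least $\vol(Q)/\tO(\delta)$ light vertices.

In any other piece, there is a power of two $D(Q)$ such that the hubs on one side with degree in $[D(Q),2D(Q))$ have total degree at least $\vol(Q)/\tO(1)$. There are at least $\delta/\tO(1)$ of them. Condition on which bundles are low. For each of these hubs, independently and with probability at least $1/2$, the average of its level-one labels over its edge ends is at least $1/4$. Typically $D_v/d_v$ is within $1/100$ of that average. Hence, typically, one side of $Q$ contains a set $Y(Q)$ of hubs with degrees in $[D(Q),2D(Q))$ such that
\begin{equation}\label{eq:Y}
|Y(Q)|\ge2,\qquad|Y(Q)|D(Q)\ge\vol(Q)/\tO(1),\qquad D_v\ge d_v/5\quad(v\in Y(Q)).
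\end{equation}

The next lemma provides the switching directions in light pieces.

\begin{lemma}\label{lem:pairs}
Let $A,B$ be disjoint sets of $m$ light vertices of $V_3$, chosen using only the information that defines $\Gamma$, where $\delta/\tO(1)\le m\le\delta$. Let $|s|\le8S$ and $kn^{-o(1)}\le\theta\le k/1000$. Typically, at least $m\theta/\tO(k)$ of the intervals $I=[j\theta,(j+1)\theta)$ contain a nominal sum from $A$, while $I+s$ contains one from $B$.
\end{lemma}

\begin{proof}
Condition on which bundles are low, and on the labels of the high bundles. Typically at least $m/3$ vertices in each of $A,B$ are low; keep only these. An edge between low bundles is off. So each remaining $D_v$ depends only on $x_v$, and the nominal sums are independent.

The probability that $D_v=j$ is twice the length of the $j$th gap between the points $1-x_u$, where $u$ ranges over the high neighbours of $v$. Typically, all but $\delta/10^4$ of the first $\delta/4$ gaps have length $\Omega(1/\delta)$.

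Modulo $k'$, the possible values of $g_v$ form an arc. In the upper range this is the whole circle. In the lower range it has length at least $3k'/4$ if $\lambda_v>1$. If $\lambda_v=1$, it is $[k'/2,k']$ translated by between $0$ and $(1/4+o(1))k'$. Moreover $s=o(k')$ in that range. So any two arcs overlap in at least one fifth of the circle, even after the shift by $s$.

For light vertices $o_v=o(n)$, and also $s=o(n)$. Consequently, for any remaining $u\in A$ and $v\in B$, a positive proportion of the intervals $I\subseteq[n/10,n/5]$ satisfy both
\[
\Pp(g_u\in I)=\Omega(\theta/n)\qquad\text{and}\qquad\Pp(g_v\in I+s)=\Omega(\theta/n).
\]
By averaging, for $\Omega(n/\theta)$ intervals these bounds hold for $\Omega(m)$ vertices on each side. The expected number of intervals counted in the lemma is therefore
\[
\Omega\bigl((n/\theta)(m\theta/n)^2\bigr)\ge m\theta/\tO(k).
\]
One vertex changes that number by at most one. McDiarmid's inequality completes the proof.
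\end{proof}

In each light piece, partition most of the light vertices of each side into sets of a common size $m=\delta/\tO(1)$. We assume the conclusion of Lemma~\ref{lem:pairs} for all pairs of these sets, all integer shifts $s$, and the two values of $\theta$ used below.

In the lower range we must also be able to move the vertices outside $V_3$. Let $V_2$ consist of the hubs outside $V_3$ and the light vertices with $t_v\in[1/8,3/8]$. Let $V_1$ be the remaining vertices, all of which are light. A vertex of $V_1$ is \emph{extreme} if $D_v\in\{0,d_v\}$. A non-extreme vertex of $V_1$ is \emph{blocked below} if it has no edge to $V_2\cup V_3$ with $H_1=1$. It is \emph{blocked above} if it has no such edge with $H_1=0$.

\begin{lemma}\label{lem:layers}
In the lower range, the following are typical.
\begin{itemize}
\item[\textup{(i)}] Every vertex $u$ has $\tO(d_u/\delta)$ light neighbours $v$ with any given value of $D_v$, or of $d_v-D_v$.
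\item[\textup{(ii)}] Every $v\in V_2$ has at least $d_v/1000$ edges to $V_3$ with each value of $H_2$.
\item[\textup{(iii)}] If a light vertex has $j\ge\log^3n$ edges with a given value of $H_1$, at least $j/10$ of them go to $V_2\cup V_3$. In particular, no vertex is blocked both ways.
\item[\textup{(iv)}] An interval of length $100T$ contains at most $85T$ nominal sums of vertices that are blocked below or are light with $d_v>2\delta$. It contains at most $85T$ nominal sums of vertices blocked above.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:conc}. For (ii), consider edges whose level-two label at $v$ lies in $[1/8,3/8]$. Typically these are at least one fifth of the edges at $v$. With probability at least $1/32$, the other end is in $V_3$ and has level-two label in $(7/8,1)$. The same holds for $(1/2,5/8)$. Chernoff's inequality gives (ii). It also gives (iii), since, given level one, each neighbour lies in $V_2\cup V_3$ independently with probability at least $1/4$.

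For (iv), condition on level one. By (iii), a vertex blocked below has $1\le D_v<\log^3n$. For each light vertex with $D_v$ in this range, fix a neighbour $u(v)$ across an on-edge. The vertex can be blocked below only if $u(v)$ is light and $t_{u(v)}\notin[1/8,3/8]$. This has probability at most $3/4$, independently of $t_v$.

Count the vertices in the interval that satisfy this necessary condition or are light with $d_v>2\delta$. The density bounds and Lemma~\ref{lem:conc} show that the conditional mean is at most $81T$. Given level one, only $\tO(k)$ vertices can contribute. By (i), each label affects $\tO(1)$ of them. McDiarmid's inequality proves the first assertion, and the second is symmetric.
\end{proof}

\subsection{The switching construction}

Fix an outcome with all the properties above. We construct an injective \emph{target} function $f:V(G)\to\mathbb Z$, beginning with a sparse reservoir of pairs.

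Choose $J$ with $4S\le2^J<8S$, and list the light pieces as $Q_1,\ldots,Q_h$. For each of them and each $0\le j\le J$, reserve a \emph{binary pair}. This consists of one light vertex from each side, with targets at distance $2^j$. For $i<h$, reserve a \emph{parity pair}, consisting of light vertices of $Q_i$ and $Q_{i+1}$ with consecutive targets. For $Q_h$, reserve one light vertex and two consecutive integers, one of which is its target. All reserved vertices are to be distinct.

These choices can be made greedily, using Lemma~\ref{lem:pairs} with $\theta=\min\{T,k\}/1000$. Call one of the intervals $[j\theta,(j+1)\theta)$ \emph{full} once it contains $\theta/100$ reserved integers. Only $\tO(k)$ integers are reserved in total, so only $n^{o(1)}$ intervals become full. Each pair has $\delta n^{-o(1)}$ candidate intervals $I$. Choose one for which the two vertices are new and neither $I$ nor $I+s$ meets a full interval. Then choose unused targets $x\in I$ and $x+s$. Every reserved target is within $T$ of its nominal sum, and each interval of length $\theta$ in the grid contains at most $\theta/100+2$ reserved integers.

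Give each other non-giant vertex the \emph{window} $[g_v-400T,g_v+400T]$, with the following exceptions in the lower range. For a vertex blocked below, use $[g_v+2T,g_v+400T]$. For a vertex blocked above, use $[g_v-400T,g_v-2T]$. For an extreme vertex, intersect its window with $[d_v,Kd_v]$. Since $2d_v\le g_v\le(k+2)d_v$ for light vertices, every window has length at least $398T$.

\begin{lemma}\label{lem:targets}
The reserved targets extend to an injective $f$ that avoids the spare reserved integer and puts each other non-giant vertex in its window. The targets of giants satisfy $|f(v)-g_v|\le Td_v/\delta$ and are at least $1000$ apart.
\end{lemma}

\begin{proof}
Regard reserved integers as windows of size one. By Hall's theorem, it suffices to check that each integer interval $I=[y,y']$ contains at most $|I|$ windows. This is clear if $|I|<200T$. Otherwise, every vertex whose window lies in $I$ has $g_v\in[y-2T,y'+2T]$.

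Suppose that we are in the upper range, or that $y>2\delta$. Among the vertices with $g_v\in[y-2T,y+98T]$, only reserved vertices, vertices blocked below, and extreme vertices with $d_v\ge y$ can have their windows in $I$. By Lemma~\ref{lem:layers}(iv), there are at most $88T$ of these. By~\eqref{eq:count}, at most $|I|-95T$ further vertices count. The total, including the spare integer, is less than $|I|$.

In the lower range, if $y'<K\delta$, the same argument applies at the right end of $I$. In the only remaining case, $|I|\ge(K-2)\delta\ge n+1$.

Place the giants greedily. By~\eqref{eq:nominal}, the permitted interval of a giant lies far above $\Lambda n/10$. Its length is at least $n^{0.79}$. By~\eqref{eq:sparse}, less than one per cent of it is occupied by other targets, and the giants already placed exclude $O(n^{0.7})$ further integers.
\end{proof}

\begin{lemma}\label{lem:outside}
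The weights can be changed within $\{1,\ldots,K\}$, without changing any edge of $\Gamma$ inside a piece, so that $w(v)=f(v)$ outside the pieces and
\begin{equation}\label{eq:demand}
|f(v)-w(v)|\le\tO(T)\,d_v/\delta
\end{equation}
in the pieces.
\end{lemma}

\begin{proof}
Initially~\eqref{eq:demand} holds at every vertex, by~\eqref{eq:nominal}. We correct successive sets of vertices and preserve this bound. The first three steps are needed only in the lower range.

First treat the extreme vertices. No edge joins a vertex with $D_v=0$ to one with $D_u=d_u$. Give weight $1$ to edges between extreme vertices of the first kind, and weight $K$ to edges between those of the second kind. By Lemma~\ref{lem:layers}(i), there are $\tO(1)$ such edges at a vertex. At an extreme vertex all weights are within $O(k/\delta)$ of $1$, or all are within $O(k/\delta)$ of $K$. So its target can be attained by changing each of its other edges by $O(k/\delta)$. The sum at any non-extreme vertex $u$ changes by $\tO(k/\delta)d_u/\delta$. In particular, each non-extreme light vertex still has $|w(v)-g_v|\le2T$.

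Next treat the other vertices of $V_1$. The windows ensure that no vertex must move in a direction in which it is blocked. To move $v$ down, choose a uniformly random edge from $v$ to $V_2\cup V_3$ with $H_1=1$, and decrease it. To move $v$ up, use an edge with $H_1=0$. The change is $O(T)=o(k')$, so the weight stays in range. By Lemma~\ref{lem:layers}(i) and (iii), the expected number of chosen edges at $u$ is at most
\[
\sum_{j=1}^{\Lambda\delta}\tO(d_u/\delta)/j=\tO(d_u/\delta).
\]
By Chernoff's inequality, some choice satisfies this bound at every $u$.

Now treat $V_2$. Spread the required change at $v$ evenly over the edges in Lemma~\ref{lem:layers}(ii), using $H_2=1$ to move down and $H_2=0$ to move up. Each edge changes by $\tO(T/\delta)=o(k'/\delta)$, so this is permitted.

Finally, suppose that the error at each vertex of $V_3$ is at most $\tau'd_\Gamma(v)$, where $\tau'=\tO(T/\delta)=o(\tau)$. Process the vertices in Lemma~\ref{lem:pieces}(iii) from last to first. Spread the current error at $v$ equally, as real changes, over its $\Gamma$-edges to pieces and to earlier vertices. By induction each edge changes by at most $2\tau'$, since $(1+2/25)(25/24)<2$. The incidence matrix of $\Gamma$ is totally unimodular. We can therefore round these changes so that each edge value and each vertex total is rounded up or down. The totals outside the pieces are already integers, and so are preserved. This proves the lemma.
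\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
For a piece $Q$ with sides $A,B$, define its \emph{imbalance} by
\[
\iota(Q)=\sum_{v\in A}(f(v)-w(v))-\sum_{v\in B}(f(v)-w(v)).
\]
By~\eqref{eq:demand}, $|\iota(Q)|\le\tO(T)\vol(Q)/\delta$. We change targets inside the pieces until every imbalance is zero, keeping $f$ injective.

Treat the light pieces in the order $Q_1,\ldots,Q_h$. Let $\iota'$ be the imbalance of the current piece $Q$ with the targets of its binary pairs omitted. Those targets contribute $\sum_{j=0}^J\pm2^j$, and exchanging the targets in a pair changes one sign. The contribution can therefore be any odd integer of absolute value less than $2^{J+1}$.

Apply Lemma~\ref{lem:pairs} with $\theta=\min\{S,k\}/1000$ and $s=\pm S$. For either sign, it gives at least
\[
\frac{\vol(Q)\min\{1,S/k\}}{\tO(\delta)}
\]
disjoint unreserved pairs $u\in A$, $v\in B$ with $f(v)-f(u)$ within $S/100$ of $\pm S$. Exchanging their targets changes $\iota'$ by $2(f(v)-f(u))$. By~\eqref{eq:ST}, these exchanges suffice to reach $|\iota'|\le3S$.

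Make $\iota'$ odd, if necessary, by exchanging the parity pair shared with the next piece. For $Q_h$, use the spare integer instead. Then choose the signs of the binary pairs so that $\iota(Q)=0$. No earlier piece is affected. Every light vertex now has $|f(v)-g_v|\le9S$.

Treat the other pieces in increasing order of $D=D(Q)$, and put $\ell=SD/\delta$. By~\eqref{eq:Y} and~\eqref{eq:ST}, we have $|\iota(Q)|/|Y(Q)|=o(\ell)$ and $|f(v)-g_v|=o(\ell)$ for $v\in Y(Q)$. We shall give each $v\in Y(Q)$ a new target within $\ell$ of $g_v$.

At every moment, each non-giant target is within $\ell$ of its nominal sum, because of the order of the pieces. For $v\in Y(Q)$, the interval $[g_v-2\ell,g_v+2\ell]$ lies above $\Lambda n/10$. So~\eqref{eq:sparse} bounds the number of non-giant targets within $\ell$ of $g_v$ by $\ell/500$. If $2D\le n^{0.3}\delta$, no giant has moved, and the giants are still $1000$ apart. Otherwise the total number of giants is $o(\ell)$. Thus at most $\ell/100$ integers within $\ell$ of $g_v$ are occupied.

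Choose new targets for the vertices of $Y(Q)$ one at a time. After $i$ choices, keep the accumulated change in imbalance within $\ell/10$ of $-i\,\iota(Q)/|Y(Q)|$, where $\iota(Q)$ is the initial imbalance. Each step offers about $\ell/5$ integers, so an unused one exists. Choose the last two targets together, with the total that makes the imbalance zero. They lie on the same side, so they move in opposite directions. At most $\ell/50+1$ choices are forbidden, and again a choice exists.

All imbalances are now zero, and every vertex of a piece satisfies
\[
|f(v)-w(v)|\le10Sd_v/\delta\le\beta\tau d_\Gamma(v).
\]
Lemma~\ref{lem:pieces}(ii) realizes the targets, changing each edge by at most $\tau$. The weights stay in $\{1,\ldots,K\}$, and the sums are the distinct numbers $f(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\delta=1$ use Nierhoff's bound. For $\delta\ge n^{5/6}$ use Theorem~\ref{thm:PW} with $\varepsilon=1/5$. Theorems~\ref{thm:small} and~\ref{thm:large}, with the same $c$, cover the remaining degrees when $n$ is large. The finitely many smaller graphs have finite irregularity strength, and are covered by increasing $C$.
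\end{proof}

\begingroup
\small
\begin{thebibliography}{99}
\setlength{\itemsep}{1pt}

\bibitem{AT}
M. Aigner and E. Triesch, Irregular assignments of trees and forests,
\emph{SIAM J. Discrete Math.} 3 (1990), 439--449.

\bibitem{AW}
N. Alon and F. Wei, Irregular subgraphs,
\emph{Combin. Probab. Comput.} 32 (2023), 269--283.

\bibitem{CTW}
T. Cao, Q. Tang and H. Wu, Irregular subgraph in a regular graph,
arXiv:2607.06465 (2026).

\bibitem{CJLORS}
G. Chartrand, M. S. Jacobson, J. Lehel, O. R. Oellermann, S. Ruiz and F. Saba, Irregular networks,
\emph{Congr. Numer.} 64 (1988), 197--210.

\bibitem{CL}
B. Cuckler and F. Lazebnik, Irregularity strength of dense graphs,
\emph{J. Graph Theory} 58 (2008), 299--313.

\bibitem{EGJ}
S. Ehard, S. Glock and F. Joos, Pseudorandom hypergraph matchings,
\emph{Combin. Probab. Comput.} 29 (2020), 868--885.

\bibitem{FL}
R. J. Faudree and J. Lehel, Bound on the irregularity strength of regular graphs,
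in \emph{Combinatorics} (Eger, 1987), Colloq. Math. Soc. J\'anos Bolyai 52, 247--256.

\bibitem{FLP}
J. Fox, S. Luo and H. T. Pham, On random irregular subgraphs,
\emph{Random Structures Algorithms} 64 (2024).

\bibitem{Freedman}
D. A. Freedman, On tail probabilities for martingales,
\emph{Ann. Probab.} 3 (1975), 100--118.

\bibitem{FGKP}
A. Frieze, R. J. Gould, M. Karo\'nski and F. Pfender, On graph irregularity strength,
\emph{J. Graph Theory} 41 (2002), 120--137.

\bibitem{KKP}
M. Kalkowski, M. Karo\'nski and F. Pfender, A new upper bound for the irregularity strength of graphs,
\emph{SIAM J. Discrete Math.} 25 (2011), 1319--1321.

\bibitem{KS}
J. Koml\'os and E. Szemer\'edi, Topological cliques in graphs II,
\emph{Combin. Probab. Comput.} 5 (1996), 79--90.

\bibitem{MX}
J. Ma and S. Xie, Finding irregular subgraphs via local adjustments,
arXiv:2406.05675 (2024).

\bibitem{MR}
M. Molloy and B. Reed, Near-optimal list colorings,
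\emph{Random Structures Algorithms} 17 (2000), 376--402.

\bibitem{MPS}
R. Montgomery, A. Pokrovskiy and B. Sudakov, Nearly-uniform degree distributions in spanning subgraphs,
arXiv:2606.30612 (2026).

\bibitem{NPS}
H. Naves, O. Pikhurko and A. Scott, How unproportional must a graph be?,
\emph{European J. Combin.} 73 (2018), 138--152.

\bibitem{Nierhoff}
T. Nierhoff, A tight bound on the irregularity strength of graphs,
\emph{SIAM J. Discrete Math.} 13 (2000), 313--323.

\bibitem{Przybylo09}
J. Przyby\l o, Linear bound on the irregularity strength and the total vertex irregularity strength of graphs,
\emph{SIAM J. Discrete Math.} 23 (2009), 511--516.

\bibitem{Przybylo22}
J. Przyby\l o, Asymptotic confirmation of the Faudree--Lehel conjecture on irregularity strength for all but extreme degrees,
arXiv:1912.07858 (2019).

\bibitem{PW}
J. Przyby\l o and F. Wei, On the asymptotic confirmation of the Faudree--Lehel conjecture for general graphs,
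\emph{Combinatorica} 43 (2023), 791--826. arXiv:2109.04317.

\bibitem{PWshort}
J. Przyby\l o and F. Wei, Short proof of the asymptotic confirmation of the Faudree--Lehel conjecture,
\emph{Electron. J. Combin.} 30 (2023), no.~4. arXiv:2109.13095.

\bibitem{RRS}
V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs,
\emph{Combin. Probab. Comput.} 15 (2006), 229--251.

\bibitem{Starr}
R. M. Starr, Quasi-equilibria in markets with non-convex preferences,
\emph{Econometrica} 37 (1969), 25--38.

\bibitem{Warnke}
L. Warnke, On the method of typical bounded differences,
\emph{Combin. Probab. Comput.} 25 (2016), 269--299.

\bibitem{Yu}
C. Yu, Induced-count discrepancy in uniform hypergraphs,
arXiv preprint, October 2026.

\end{thebibliography}
\endgroup
\end{document}
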